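# Zeros and approximation of the ferromagnetic Potts partition function up to the order-disorder threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the partition function of the ferromagnetic $q$-state Potts model, $q\ge 3$, on an arbitrary weighted graph. Let $B_q=2(q-1)\ln(q-1)/(q-2)$. We prove that the partition function has no zeros in a complex neighborhood of the systems in which the total interaction of every vertex is at most $(1-\delta)B_q$, provided that either $q$ is large or the individual interactions are small, in terms of $\delta$ alone. The constant $B_q$ is optimal. As a consequence, once $\max\{q,\Delta\}$ is large enough in terms of $\delta$, we obtain a deterministic polynomial time approximation scheme on all graphs of maximum degree $\Delta$ at inverse temperatures up to $(1-\delta)\beta_o$. Here $\beta_o$ is the order-disorder threshold, above which the problem is #BIS-hard. Thus, unless #BIS can be approximated efficiently, the approximation threshold is $(1+o(1))\beta_o$. This range extends past the uniqueness threshold.

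## 1. Introduction and main results

The ferromagnetic Potts model with $q\geq 3$ colors is the standard example of a system with a first order phase transition, see [Gr06]. In this paper we ask at which temperatures its partition function can be efficiently approximated on every graph of a given maximum degree, and we approach the question through complex zeros.

Let $V=\{1,\ldots,n\}$. Given *interactions* $J=(J_{ij})$, indexed by unordered pairs of distinct vertices, and an *external field* $b=(b_i)$, the partition function is
$$Z(J,b)=\sum_{\sigma:\,V\to\{1,\ldots,q\}}\exp\Big\{\sum_{i<j}J_{ij}\,[\sigma_i=\sigma_j]+\sum_i b_i\,[\sigma_i=1]\Big\},$$
where $[\,\cdot\,]$ denotes the indicator. The model is *ferromagnetic* if all $J_{ij}\ge 0$. Expanding the product over pairs gives the Fortuin–Kasteleyn form
$$Z(J,b)=\sum_{A}\ \prod_{e\in A}\big(e^{J_e}-1\big)\prod_{C}\big(q-1+e^{b(C)}\big),\qquad b(C)=\sum_{i\in C}b_i. \tag{1.0.1}$$
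Here $A$ ranges over all sets of pairs, and $C$ ranges over the vertex sets of the connected components, or *clusters*, of the graph $(V,A)$. We use (1.0.1) to define $Z$ for real $q$.

For the Ising model, A. Barvinok and N. Barvinok [BB21] found the optimal zero-free region described by the total interaction of each vertex. For $q\geq 3$, we show that the corresponding constant is
$$B_q=\frac{2(q-1)\ln (q-1)}{q-2}.$$

**(1.1) Theorem.** *For every $0<\delta<1$ there exist $q_0,\kappa,\rho>0$ with the following property. Let $q\ge 3$ be real and let $J_{ij}\ge0$ satisfy*
$$\sum_{j:\,j\ne i}J_{ij}\ \le\ (1-\delta)B_q\quad\text{for}\quad i=1,\ldots,n. \tag{1.1.1}$$
*Suppose that either $q\ge q_0$, or $J_{ij}\le\kappa$ for all $i,j$. Then*
$$Z(J+\zeta,\,b)\ne0$$
*for all complex $\zeta=(\zeta_{ij})$ and $b=(b_i)$ such that*
$$\sum_{j:\,j\ne i}|\zeta_{ij}|\le\rho\quad\text{and}\quad |b_i|\le\rho\quad\text{for}\quad i=1,\ldots,n.$$

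For a graph $G$ and $\beta\geq 0$, let $Z_G(\beta)$ be the partition function with $J_{ij}=\beta$ on the edges of $G$, with $J_{ij}=0$ elsewhere, and with $b=0$. The *order-disorder threshold* for degree $\Delta$ is
$$\beta_o(q,\Delta)=\ln\frac{q-2}{(q-1)^{1-2/\Delta}-1}.$$
Galanis, Štefankovič, Vigoda and Yang [G+16] proved the following for all integers $q,\Delta\ge3$ and all $\beta>\beta_o(q,\Delta)$: approximating $Z_G(\beta)$ on graphs of maximum degree $\Delta$ is #BIS-hard, that is, at least as hard as approximately counting independent sets in bipartite graphs. It is then natural to ask whether the problem is tractable below $\beta_o$. We answer this question up to a factor $1+o(1)$ in $\beta$.

**(1.2) Theorem.** *For every $0<\delta<1$ there is $K$ with the following property. Let $q,\Delta\ge3$ be integers with $\max\{q,\Delta\}\ge K$, and let*
$$0\le\beta\le(1-\delta)\,\beta_o(q,\Delta).$$
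*Then a deterministic algorithm, given an $n$-vertex graph $G$ of maximum degree at most $\Delta$ and $0<\epsilon<1$, approximates $Z_G(\beta)$ within relative error $\epsilon$ in $(n/\epsilon)^{O(\ln\Delta)}$ time. The implied constant depends only on $q$ and $\delta$.*

The running time is polynomial for a fixed $\Delta$ and quasi-polynomial in general. The same algorithm approximates $Z(J,0)$ for every $J$ covered by Theorem 1.1.

We do not close the window $(1-\delta)\beta_o<\beta\le\beta_o$, and we obtain nothing new when $q$ and $\Delta$ are both small.

We prove Theorem 1.1 in Sections 2 and 3, and Theorem 1.2 in Section 4. First we compare them with earlier work.

**(1.3) The constant $B_q$ cannot be increased.** Fix an integer $q\ge3$ and let $J_{ij}=z/n$ for all pairs. For real $z\geq0$, the limit of $n^{-1}\ln Z(J,0)$ equals $\ln q+z/(2q)$ if $z\le B_q$, and is strictly larger if $z>B_q$, see [EW90].

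Suppose that Theorem 1.1 held with $1+\delta$ in place of $1-\delta$. For large $n$, the functions $n^{-1}\ln Z$ would then be holomorphic in a fixed complex neighborhood of $[0,(1+\delta)B_q]$, with real parts uniformly bounded above. By Vitali's theorem their limit would be analytic there, which it is not.

**(1.4) Earlier algorithms.** For $q=2$, Jerrum and Sinclair [JS93] gave a randomized algorithm that works at all temperatures.

For $q\ge3$ and general graphs, Dobrushin's condition covers $\beta<2/\Delta$. Rapid mixing results [B+16], [B+22] and the zero-free region of [C+20] reach roughly $\beta=(\ln q)/\Delta$ for large $q$. When $q$ and $\Delta$ are large, this is about half of $\beta_o$.

The closest result that we know of is due to Carlson, Davies, Fraiman, Kolla, Potukuchi and Yap [C+24]. Their polymer expansion comes within a factor $1-\delta$ of $\beta_o$ when $\Delta$ is large and $q$ is at least a power of $\Delta$. Theorem 1.2 needs no relation between $q$ and $\Delta$. In particular, it applies to three colors and large degrees, where it reaches $\Delta\beta=(1-\delta)\,4\ln2$.

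More precise results are available for special graphs, for example for random regular graphs and large $q$ in [H+23]. For the location of the transition on high-dimensional lattices, see [BC03].

**(1.5) Uniqueness is not the barrier.** On the $\Delta$-regular tree, the Gibbs measure ceases to be unique at a value $\beta_u<\beta_o$, see [Ha96] and [G+16]. Above $\beta_u$, the Glauber dynamics mixes exponentially slowly on random regular graphs [C+23]. As $\Delta$ grows, $\Delta\beta_u$ tends to a limit smaller than $B_q$; for large $q$ this limit is about $\ln q$, whereas $B_q$ is about $2\ln q$.

Hence for small $\delta$ our results pass $\beta_u$. For a fixed $q\geq 3$ and growing $\Delta$, we know of no earlier algorithm that does so on all graphs.

The proof of Theorem 1.1 rests on a statement about real interactions. For $J\ge0$ and $b=0$, the terms of (1.0.1), divided by their sum, define the *random-cluster measure* $\mathbf P_J$ on the sets $A$. We write $\mathbf E_J$ for the expectation and $C_v$ for the cluster containing $v$.

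**(1.6) Theorem.** *For every $0<\delta<1$ there exist $q_1,\kappa_1>0$ and $0<\gamma\le1$ with the following property. Let $q\ge3$ be real and let $J\ge0$ satisfy* (1.1.1). *Suppose that either $q\ge q_1$, or $J_{ij}\le\kappa_1$ for all $i,j$. Then*
$$\mathbf E_J\,e^{\gamma|C_v|}\le3\quad\text{for all}\quad v\in V.$$

**(1.7) What is new and what is borrowed.** The plan comes from [BB21]. One shows by induction on the faces of a cube that neighboring partial sums make a small angle, using only the total interaction of each vertex, and then one interpolates.

In [BB21] the faces are obtained by fixing spins. An argument valid for all ways of fixing spins would also apply to a tree whose leaves all have the same color, and such a tree orders at $\beta_u$ already. We therefore work on the cube of edge sets $A$ and use only the faces obtained by deleting vertices. The contraction estimate of [BB21] is replaced by a coupling, in the spirit of disagreement percolation [BM94]. For another derivation of analyticity from a coupling, see [Ot20].

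The main new ingredient is Theorem 1.6. Its proof combines three known tools.

- Bencs, Borbényi and Csikvári [B+23] bound the random-cluster partition function from below by that of a two-state system. We use a stochastic domination form of this comparison. The two-state system is an Ising model, and its field is positive when the total interaction is below $B_q$.
- A positive field allows us to control fluctuations by the GHS inequality [G+70], as is done, for example, in [DM10]. This shows that large clusters are rather unlikely.
- The decision tree method of Duminil-Copin, Raoufi and Tassion [D+19], in the form given by Hutchcroft [Hu20], improves this to exponential decay. Lemma 3.3 below is a version of Hutchcroft's differential inequality.

## 2. Proof of Theorem 1.1

In this section we deduce Theorem 1.1 from Theorem 1.6.

**(2.1) Definitions and notation.** Let $J\ge0$ and $q\geq 1$. A pair $e$ with $J_e>0$ is an *edge*, and we put $w_e=e^{J_e}-1$. An edge is *open* if it belongs to $A$ and *closed* otherwise.

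For $U\subset V$, let $Z_U$ and $\mathbf P_{J,U}$ be the partition function and the random-cluster measure of the system restricted to $U$, with $Z_\emptyset=1$. Up to a positive factor, $Z_U(J,0)$ is the partial sum of (1.0.1) over the face on which all edges meeting $V\setminus U$ are closed.

Given the states of all other edges, $e$ is open with probability $w_e/(1+w_e)$ if its ends are joined by an open path avoiding $e$, and with probability $w_e/(q+w_e)$ otherwise. We use the following standard consequences, see Chapter 3 of [Gr06].

(a) The probability that an edge is open, given the states of some other edges, is non-decreasing in those states and in $J$. The expectation of an increasing function of $A$ is non-decreasing in $J$.

(b) Increasing functions of $A$ are non-negatively correlated (the FKG inequality).

(c) Given the states of any other edges, $e$ is open with probability at most $p_e=w_e/(1+w_e)$.

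(d) Let $C\subset U$. Given the states of all edges meeting $C$, with all edges between $C$ and $U\setminus C$ closed, the configuration inside $U\setminus C$ has law $\mathbf P_{J,U\setminus C}$.

We begin by showing that the effect of deleting a vertex can be confined to its cluster.

**(2.2) Lemma.** *Let $v\in U\subset V$. There is a random triple $(C,H,H')$, where $v\in C\subset U$ and $H'\subset H$ are sets of edges with both ends in $C$, such that the following holds.*

1. *The set $C$ is distributed as $C_v$ under $\mathbf P_{J,U}$.*
2. *If, given $(C,H,H')$, we draw $A_0$ from $\mathbf P_{J,U\setminus C}$, then $H\cup A_0$ has law $\mathbf P_{J,U}$ and $H'\cup A_0$ has law $\mathbf P_{J,U\setminus\{v\}}$.*
3. *For any numbers $x_e\ge0$,*
$$\mathbf E\sum_{e\in H}x_e\ \le\ \mathbf E\sum_{i\in C}\ \sum_{e\ni i}p_ex_e.$$

*Proof.* Regard $\mathbf P_{J,U\setminus\{v\}}$ as the measure on $U$ in which the edges at $v$ have weight $0$. We build two configurations $A$ and $A'$, one edge at a time. Let $C$ be the set of vertices joined to $v$ by edges already declared open in $A$, so that initially $C=\{v\}$.

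As long as some unexamined edge inside $U$ meets $C$, take the first such edge in a fixed order and draw a new uniform number $u\in[0,1]$. Declare the edge open in $A$ if $u$ is less than its $\mathbf P_{J,U}$-probability of being open, given the states in $A$ of the edges examined so far. Do the same for $A'$ and $\mathbf P_{J,U\setminus\{v\}}$, with the same $u$. By (a), every edge declared open in $A'$ is open in $A$.

When the process stops, $C$ is the cluster of $v$ in $A$, the examined edges are those that meet $C$, and the edges leaving $C$ are closed in both configurations. Let $H$ and $H'$ be the sets of examined edges that are open in $A$ and $A'$ respectively.

Every state was drawn from its correct conditional distribution. Hence completing either configuration according to its conditional law gives the required measure. By (d), both conditional laws are $\mathbf P_{J,U\setminus C}$. This proves Parts 1 and 2.

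By (c), the probability that $e$ is examined and found open is at most $p_e$ times the probability that $e$ is examined. Part 3 follows. $\square$

Next comes the induction on faces.

**(2.3) Lemma.** *Let $J\ge0$, let $\zeta$ and $b$ be complex, and put $\bar J_{ij}=J_{ij}+|\zeta_{ij}|$. Suppose that for some $0<\gamma\le1$ we have*
$$\mathbf E_{\bar J}\,e^{\gamma|C_v|}\le3\quad\text{for all}\quad v\in V.$$
*Suppose also that $\sum_j|\zeta_{ij}|\le\rho$ and $|b_i|\le\rho$ for all $i$, where $\rho\le\gamma^3/400$. Then $Z(J+\zeta,b)\ne0$.*

*Proof.* All edges and probabilities below refer to $\bar J$. For an edge $e$ and a set $D\subset V$, let
$$r_e=\frac{e^{J_e+\zeta_e}-1}{e^{\bar J_e}-1}\qquad\text{and}\qquad y_D=\frac{q-1+e^{b(D)}}{q}.$$
Since $|e^z-1|\le e^{|z|}-1$, we have
$$|r_e|\le1,\qquad p_e|1-r_e|=\frac{\big|e^{|\zeta_e|}-e^{\zeta_e}\big|}{e^{|\zeta_e|}}\le2|\zeta_e|,\qquad |y_D-1|\le e^{\rho|D|}-1. \tag{2.3.1}$$
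For $U\subset V$, put
$$M(U)=\frac{Z_U(J+\zeta,b)}{Z_U(\bar J,0)}=\mathbf E_{\bar J,U}\prod_{e\in A}r_e\prod_Dy_D,$$
where $D$ ranges over the clusters of $(U,A)$. The denominator is positive and $M(\emptyset)=1$. We prove by induction on $|U|$ that $M(U)\ne0$ and that
$$\left|\frac{M(U)}{M(U\setminus\{v\})}-1\right|\ \le\ 1-e^{-\gamma/2}\quad\text{for all}\quad v\in U. \tag{2.3.2}$$
In particular, deleting a vertex rotates the partial sum through a small angle.

Fix $v\in U$ and take $(C,H,H')$ from Lemma 2.2. Let $R$ and $R'$ be the products of $r_e$ over $H$ and over $H'$. Let $Y=y_C$, and let $Y'$ be the product of $y_D$ over the clusters of $(C\setminus\{v\},H')$. By Part 2 of Lemma 2.2,
$$M(U)-M(U\setminus\{v\})=\mathbf E\Big[(RY-R'Y')\,M(U\setminus C)\Big].$$
Deleting the vertices of $C\setminus\{v\}$ one by one and using the induction hypothesis, we get
$$|M(U\setminus C)|\le e^{\gamma|C|/2}\,|M(U\setminus\{v\})|.$$
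By (2.3.1) and the inclusion $H'\subset H$,
$$|RY-R'Y'|\ \le\ |R-R'|+|Y-1|+|Y'-1|\ \le\ X+2\big(e^{\rho|C|}-1\big),$$
where
$$X=\min\Big\{2,\ \sum_{e\in H}|1-r_e|\Big\}.$$
Therefore the left hand side of (2.3.2) is at most
$$\mathbf E\big[Xe^{\gamma|C|/2}\big]+2\,\mathbf E\big[(e^{\rho|C|}-1)e^{\gamma|C|/2}\big]. \tag{2.3.3}$$

By (a), we have $\mathbf Ee^{\gamma|C|}\le3$, and so $\mathbf E|C|\le3/\gamma$. Part 3 of Lemma 2.2 and (2.3.1) give
$$\mathbf EX^2\le2\,\mathbf E\sum_{e\in H}|1-r_e|\le4\rho\,\mathbf E|C|\le\frac{12\rho}{\gamma}.$$
By the Cauchy–Schwarz inequality, the first term of (2.3.3) is at most $6\sqrt{\rho/\gamma}\le0.3\gamma$.

By convexity, $e^{\rho|C|}-1\le(2\rho/\gamma)e^{\gamma|C|/2}$. Hence the second term is at most $12\rho/\gamma\le0.03\gamma$.

Since $0.33\gamma\le3\gamma/8\le1-e^{-\gamma/2}$, we obtain (2.3.2). It implies that $M(U)\ne0$, which completes the induction. $\square$

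**(2.4) Proof of Theorem 1.1.** Let $q_1,\kappa_1,\gamma$ be the constants of Theorem 1.6 for $\delta/2$. Put
$$q_0=q_1,\qquad\kappa=\frac{\kappa_1}{2},\qquad\rho=\min\Big\{\delta,\ \frac{\kappa_1}{2},\ \frac{\gamma^3}{400}\Big\}.$$
As $B_q\ge2$, the interactions $\bar J_{ij}=J_{ij}+|\zeta_{ij}|$ satisfy (1.1.1) with $\delta/2$ in place of $\delta$. If all $J_{ij}\le\kappa$, then all $\bar J_{ij}\le\kappa_1$. Thus Theorem 1.6 applies to $\bar J$, and Lemma 2.3 completes the proof. $\square$

## 3. Proof of Theorem 1.6

Throughout this section, $q\ge3$ and
$$L=\ln(q-1),\qquad m=\frac{q-2}{q}=\tanh\frac L2.$$
Given $J\ge0$ and $\tau>0$, define
$$a_{ij}=\frac{q\,J_{ij}}{4(q-1)}\qquad\text{and}\qquad h_i=\frac{(1-\tau)L}{2}-m\sum_{j:\,j\ne i}a_{ij}.$$
Let $\langle\,\cdot\,\rangle$ denote the expectation in the Ising model on $\{-1,1\}^n$ with weights
$$\exp\Big\{\sum_{i<j}a_{ij}\xi_i\xi_j+\sum_ih_i\xi_i\Big\}.$$
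We use the FKG and Griffiths inequalities for this model, see Chapter 3 of [FV18].

First, we compare the two models.

**(3.1) Lemma.** *For every vertex $v$ and every integer $k\ge4/\tau$,*
$$\mathbf P_J\big(|C_v|\ge k\big)\ \le\ m-\langle\xi_v\rangle.$$

*Proof.* Let $\lambda=e^{\tau L}$. Consider pairs $(A,S)$, where $S$ is a union of clusters of $A$. Give such a pair the weight
$$\lambda^{|S|}\,(q-1)^{\#\{\text{clusters outside }S\}}\prod_{e\in A}w_e,$$
and let $\mathbf Q$ be the resulting probability measure. We estimate $\mathbf Q(v\in S)$ from both sides.

The $\mathbf Q$-law of $A$ has density proportional to
$$\prod_C\frac{q-1+\lambda^{|C|}}{q}$$
with respect to $\mathbf P_J$. This density is increasing in $A$, because
$$q(q-1+st)-(q-1+s)(q-1+t)=(q-1)(s-1)(t-1)\ge0\quad\text{for}\quad s,t\ge1.$$
Given $A$, the probability that $v\in S$ equals $\lambda^{|C_v|}/(q-1+\lambda^{|C_v|})$. This is an increasing function of $A$, and it is always at least $1/q$. If $|C_v|\ge k$, then $\lambda^{|C_v|}\ge(q-1)^4\ge8(q-1)$, and the probability is at least $8/9\ge1/q+1/2$. By the FKG inequality,
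$$\mathbf Q(v\in S)\ \ge\ \frac1q+\frac12\,\mathbf P_J\big(|C_v|\ge k\big). \tag{3.1.1}$$

For $U\subset V$, let $J(U)$ be the sum of the interactions inside $U$. Let $W(U)$ be the zero-field partition function on $U$ with $q-1$ in place of $q$. Summing over $A$, we see that the $\mathbf Q$-probability of $S$ is proportional to
$$\lambda^{|S|}e^{J(S)}\,W(V\setminus S).$$
Write
$$W(U)=(q-1)^{|U|}\,e^{J(U)/(q-1)}\,g(U).$$

We claim that $g$ is increasing in $U$. Adding an isolated vertex multiplies $W$ by $q-1$. Opening an edge lowers the number of clusters by at most one, so adding an edge $e$ to the system multiplies $W$ by at least $1+w_e/(q-1)$. By convexity, $1+w_e/(q-1)\ge e^{J_e/(q-1)}$. The claim follows.

Thus the law of $S$ has density proportional to the decreasing function $S\mapsto g(V\setminus S)$ with respect to the probability measure
$$\nu(S)\ \propto\ \lambda^{|S|}(q-1)^{|V\setminus S|}\exp\Big\{J(S)+\frac{J(V\setminus S)}{q-1}\Big\}.$$
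Put $\xi_i=-1$ for $i\in S$ and $\xi_i=1$ otherwise. Up to an additive constant, the pair $\{i,j\}$ contributes to $\ln\nu$ the amount
$$\frac{J_{ij}}4\Big((1-\xi_i)(1-\xi_j)+\frac{(1+\xi_i)(1+\xi_j)}{q-1}\Big)=a_{ij}\xi_i\xi_j-m\,a_{ij}(\xi_i+\xi_j)+\text{const}.$$
Similarly, the vertex $i$ contributes $(1-\tau)L\xi_i/2$. Hence $\nu$ is the Ising model defined above. By the FKG inequality for $\nu$,
$$\mathbf Q(v\in S)\le\nu(v\in S)=\frac{1-\langle\xi_v\rangle}{2}.$$
Since $1/q=(1-m)/2$, the lemma follows from (3.1.1). $\square$

The constant $B_q$ enters in the next lemma, where it makes the fields $h_i$ positive.

**(3.2) Lemma.** *Suppose that $J$ satisfies* (1.1.1) *and that $0<\tau\le\delta/2$. Let $J_{\max}=\max J_{ij}$. Then for every $v$,*
$$m-\langle\xi_v\rangle\ \le\ \min\left\{2(q-1)^{-\delta/2},\quad\frac\tau\delta+\frac{3\sqrt{J_{\max}}}{2\,\delta^{3/2}}\right\}.$$

*Proof.* Condition (1.1.1) says that
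$$\sum_ja_{ij}\le a,\qquad\text{where}\quad a=\frac{(1-\delta)L}{2m}.$$
Hence
$$h_i\ge h,\qquad\text{where}\quad h=\frac{(\delta-\tau)L}{2}\ge\frac{\delta L}{4}>0.$$
By the Griffiths inequalities, $\langle\xi_i\rangle\ge\tanh h\ge1-2e^{-2h}$ for all $i$. This gives the first bound.

For the second bound, replace all fields $h_i$ by $th_i$. By the GHS inequality [G+70], $\langle\xi_j\rangle$ is a concave function of $t\ge0$, and it vanishes at $t=0$. So its derivative at $t=1$ is at most its value there:
$$\sum_lh_l\operatorname{Cov}(\xi_j,\xi_l)\le\langle\xi_j\rangle\le1.$$
The covariances are non-negative, and therefore $\sum_l\operatorname{Cov}(\xi_j,\xi_l)\le1/h$. We also have $a_{ij}\le3J_{\max}/8$ and $a/h\le2/(m\delta)\le6/\delta$. Consequently, for every $i$,
$$\operatorname{Var}\Big(\sum_ja_{ij}\xi_j\Big)\le\frac{3J_{\max}}8\cdot\frac ah\le s^2,\qquad\text{where}\quad s=\frac32\sqrt{\frac{J_{\max}}{\delta}}.$$
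Conditioning on all spins other than $\xi_i$ and using that $\tanh$ is $1$-Lipschitz, we obtain
$$\langle\xi_i\rangle=\Big\langle\tanh\Big(h_i+\sum_ja_{ij}\xi_j\Big)\Big\rangle\ \ge\ \tanh\Big(h_i+\sum_ja_{ij}\langle\xi_j\rangle\Big)-s. \tag{3.2.1}$$

Choose $i$ with the smallest $\langle\xi_i\rangle$ and write $\langle\xi_i\rangle=m-x$. We may assume that $x>0$, and we know that $x\le m$. Then
$$h_i+\sum_ja_{ij}\langle\xi_j\rangle\ \ge\ y,\qquad\text{where}\quad y=\frac{(1-\tau)L}{2}-ax,$$
and $0<h\le y\le L/2$. Since $\tanh$ is concave on $[0,L/2]$,
$$\tanh y\ \ge\ \frac{2my}{L}=m(1-\tau)-(1-\delta)x.$$
Substituting into (3.2.1), we get $m-x\ge m-\tau-(1-\delta)x-s$. Hence $x\le(\tau+s)/\delta$, which is the second bound. $\square$

Lemmas 3.1 and 3.2 make large clusters unlikely, but they give no decay in $k$. To obtain decay, we use the decision tree inequality of [O+05]. It was extended to monotonic measures, that is, measures with the property (a) of Section 2.1, in [D+19]. The two-function form that we need is in Section 2 of [Hu20], and reads as follows.

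Let $f$ and $g$ be $\{0,1\}$-valued functions of $A$, with $f$ increasing. Suppose that an algorithm determines $g$ by examining edges one at a time, each choice depending on the states found so far. Let $\pi_e$ be the probability that it examines $e$. Then, for a random-cluster measure with $q\ge1$,
$$\operatorname{Cov}(f,g)\ \le\ \sum_e\pi_e\operatorname{Cov}\big(f,[e\in A]\big). \tag{3.2.2}$$

For a fixed $J\geq 0$, $t>0$ and a positive integer $k$, put
$$\chi(t,k)=\max_{u\in V}\ \mathbf E_{tJ}\min\{|C_u|,k\}.$$
By (a), this quantity is non-decreasing in $t$.

**(3.3) Lemma.** *Suppose that $\chi(t,k)\le\theta k$ for some $0<\theta\le1/8$. Then for every $v$ and every $0<s\le t$,*
$$\mathbf P_{sJ}\big(|C_v|\ge k\big)\ \le\ \Big(\frac st\Big)^{1/(4\theta)}\,\mathbf P_{tJ}\big(|C_v|\ge k\big).$$

*Proof.* Let $f=[\,|C_v|\ge k\,]$ and $\psi(r)=\mathbf E_{rJ}f$. Fix $0<r\le t$ and work with $\mathbf P_{rJ}$.

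Choose a random set $\Gamma\subset V$, independent of $A$, that contains each vertex independently with probability $1/k$. For every $u$, the probability that $C_u$ meets $\Gamma$ is at most $\chi(r,k)/k\le\theta$. If $|C_v|\ge k$, then $C_v$ meets $\Gamma$ with conditional probability at least $1-1/e$.

For a fixed $\Gamma$, the function $g=[\,C_v\cap\Gamma\ne\emptyset\,]$ is determined by exploring the clusters of the vertices of $\Gamma$. This exploration examines an edge only if the cluster of one of its ends meets $\Gamma$.

Apply (3.2.2) and average over $\Gamma$. The average of $\pi_e$ is at most $2\theta$. The average of the left hand side is at least $(1-1/e-\theta)\psi(r)\ge\psi(r)/2$. The covariances on the right are non-negative, and hence
$$\sum_e\operatorname{Cov}\big(f,[e\in A]\big)\ \ge\ \frac{\psi(r)}{4\theta}.$$
Differentiating the weights, we get
$$r\psi'(r)=\sum_e\frac{rJ_e}{1-e^{-rJ_e}}\operatorname{Cov}\big(f,[e\in A]\big)\ \ge\ \frac{\psi(r)}{4\theta}.$$
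Thus $r^{-1/(4\theta)}\psi(r)$ is non-decreasing on $(0,t]$, as required. $\square$

**(3.4) Lemma.** *Suppose that $\chi(1,k_0)\le\eta k_0$ for some positive integer $k_0$ and some $0<\eta\le1/200$. Then for every $v$ and every $0<s\le e^{-49\eta}$,*
$$\mathbf P_{sJ}\big(|C_v|\ge k\big)\le\exp\Big\{-\frac{k}{81k_0}\Big\}\quad\text{for all}\quad k\ge k_0.$$

*Proof.* For $j\ge0$, put
$$k_j=2^jk_0,\qquad\theta_j=\eta\Big(\frac23\Big)^j,\qquad t_0=1,\qquad t_{j+1}=t_j\exp\Big\{-12\eta\Big(\frac34\Big)^j\Big\},$$
and let $\chi_j=\chi(t_j,k_j)$. We prove by induction that $\chi_j\le\theta_jk_j$. For $j=0$ this is the hypothesis.

Suppose that it holds for $j$. By Lemma 3.3, Markov's inequality and the bound $e^{-x}\le1/x$, for every $u$ we have
$$\mathbf P_{t_{j+1}J}\big(|C_u|\ge k_j\big)\le\exp\Big\{-3\Big(\frac98\Big)^j\Big\}\frac{\chi_j}{k_j}\le\frac13\Big(\frac89\Big)^j\frac{\chi_j}{k_j}.$$
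Since $\min\{c,2k\}\le\min\{c,k\}+k\,[c\ge k]$, it follows that
$$\chi_{j+1}\le\Big(1+\frac13\Big(\frac89\Big)^j\Big)\chi_j. \tag{3.4.1}$$
In particular, $\chi_{j+1}\le\frac43\theta_jk_j=\theta_{j+1}k_{j+1}$, which completes the induction.

Multiplying the inequalities (3.4.1), we get $\chi_j\le e^3\eta k_0$ for all $j$. The numbers $t_j$ decrease to $t=e^{-48\eta}$, and so
$$\chi(t,k)\le e^3\eta k_0\quad\text{for all}\quad k.$$
For $k\ge k_0$, apply Lemma 3.3 with $\theta=e^3\eta k_0/k\le1/8$. As $s/t\le e^{-\eta}$, the probability in question is at most $\exp\{-k/(4e^3k_0)\}$. It remains to note that $4e^3<81$. $\square$

**(3.5) Proof of Theorem 1.6.** We put
$$\eta=\frac{\delta}{200},\qquad\tau=\frac{\delta^2}{1600},\qquad\kappa_1=10^{-8}\delta^5,\qquad q_1=1+\Big(\frac{800}{\delta}\Big)^{4/\delta},$$
$$k_*=\Big\lceil\frac4\tau\Big\rceil,\qquad k_0=\Big\lceil\frac{2k_*}{\eta}\Big\rceil,\qquad\gamma=\frac1{162k_0}.$$
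Let $J'=e^{\delta/2}J$. Since $(1-\delta)e^{\delta/2}\le1-\delta/2$, the interactions $J'$ satisfy (1.1.1) with $\delta/2$ in place of $\delta$. We apply Lemma 3.2 to $J'$ and $\delta/2$.

- If $q\ge q_1$, the first bound of that lemma is $2(q-1)^{-\delta/4}\le\eta/2$.
- If all $J_{ij}\le\kappa_1$, then $J'_{\max}\le2\kappa_1$, and the second bound is at most $\eta/4+6\cdot10^{-4}\delta\le\eta/2$.

In either case, Lemma 3.1 gives $\mathbf P_{J'}(|C_u|\ge k_*)\le\eta/2$ for all $u$. Hence
$$\mathbf E_{J'}\min\{|C_u|,k_0\}\le k_*+\frac{\eta k_0}{2}\le\eta k_0.$$

Now apply Lemma 3.4 to $J'$, with $s=e^{-\delta/2}\le e^{-49\eta}$. We obtain
$$\mathbf P_J\big(|C_v|>x\big)\le e^{1/81}e^{-2\gamma x}\quad\text{for all}\quad x\ge0,$$
where for $x\le k_0$ the bound is trivial. Therefore
$$\mathbf E_J\,e^{\gamma|C_v|}=1+\int_0^\infty\gamma e^{\gamma x}\,\mathbf P_J\big(|C_v|>x\big)\,dx\le1+e^{1/81}<3.\qquad\square$$

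**(3.6) The remaining window.** The argument loses a factor in the temperature at two places. The variance bound in Lemma 3.2 deteriorates as the Ising field tends to $0$, and Lemma 3.4 lowers all the interactions by a fixed factor. We do not know whether the clusters have uniform exponential tails for every $\beta<\beta_o(q,\Delta)$ on all graphs of maximum degree $\Delta$.

## 4. Approximation

Fix $q$ and $\delta$, and let $J$ satisfy the hypotheses of Theorem 1.1. Let $\Delta\ge2$ bound the degrees in the graph of non-zero interactions. We approximate $Z(J,0)$ by the interpolation method of [Ba16], in the form given by Patel and Regts [PR17]. We count arithmetic operations, and implied constants depend only on $q$ and $\delta$.

**(4.1) A zero-free neighborhood of $[0,1]$.** Let
$$p(z)=q^{-n}Z(zJ,0),\qquad\text{so that}\quad p(0)=1.$$
Let $\mathcal N$ be the set of $z\in\mathbb C$ within distance $\min\{1,\rho/B_q\}$ of $[0,1]$. For $z\in\mathcal N$, take the nearest point $t\in[0,1]$ and apply Theorem 1.1 to $tJ$ and $\zeta=(z-t)J$. This shows that $p(z)\ne0$. Moreover, by (1.0.1),
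$$|p(z)|\le\exp\Big\{|z|\sum_eJ_e\Big\}\le e^{nB_q}\quad\text{for}\quad z\in\mathcal N.$$

**(4.2) Truncating the Taylor series.** By Lemma 2.2.3 of [Ba16], there are $R>1$ and a polynomial $\phi$, both depending only on $\mathcal N$, such that $\phi(0)=0$, $\phi(1)=1$ and $\phi$ maps the disc $|z|\le R$ into $\mathcal N$. The function
$$\ln p(\phi(z))=\sum_{k\ge1}c_kz^k$$
is holomorphic in that disc, and its real part is at most $nB_q$. By Carathéodory's inequality, $|c_k|\le2nB_qR^{-k}$.

Hence $c_1+\ldots+c_\ell$ approximates $\ln p(1)$ within additive error $\epsilon/2$ for some $\ell=O(\ln(n/\epsilon))$. The numbers $c_1,\ldots,c_\ell$ are obtained from the first $\ell$ Taylor coefficients of $\ln p$ in time polynomial in $\ell$.

**(4.3) Computing the coefficients of $\ln p$.** For a set $F$ of edges, let $p_F$ be defined in the same way as $p$, with all interactions outside $F$ set to $0$. Define the power series
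$$\Phi_F=\sum_{H\subset F}(-1)^{|F\setminus H|}\ln p_H.$$
By Möbius inversion, $\ln p=\sum_F\Phi_F$.

If $F$ splits into two non-empty vertex-disjoint parts, then $\ln p_H$ is additive over the parts, and so $\Phi_F=0$. Furthermore, as a series in the variables $e^{zJ_e}-1$ with $e\in F$, the function $\Phi_F$ vanishes whenever one of the variables is $0$. Hence $\Phi_F=O(z^{|F|})$.

Thus only connected sets of at most $\ell$ edges contribute to the first $\ell$ coefficients. There are $n\Delta^{O(\ell)}$ such sets, and they can be listed in $n^{O(1)}\Delta^{O(\ell)}$ time, see [PR17]. For each of them, we compute $\Phi_F$ to order $\ell$ directly from (1.0.1) in $4^\ell\ell^{O(1)}$ operations. The total cost is $(n/\epsilon)^{O(\ln\Delta)}$.

For the hard-core model, the Ising model and proper colorings, Yin and Zhang [YZ26] recently removed the dependence of such exponents on the degree. We do not attempt that here.

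**(4.4) Proof of Theorem 1.2.** It remains to compare $\beta_o$ with $B_q/\Delta$. Put
$$s=q-1,\qquad x=\frac2\Delta,\qquad y=\frac{s^x-1}{s-1}.$$
By Bernoulli's inequality, $y\le x$. Also $y\le s^{x-1}\le s^{-1/3}$. Hence $y\le\delta/2$ if $K$ is large enough.

We have $e^{\beta_o}=s^x/(1-y)$ and $y\le xs^x\ln s/(s-1)$. Using $(s-1)(1-y)=s-s^x$, we obtain
$$\beta_o\ \le\ x\ln s+\frac y{1-y}\ \le\ \frac{xs\ln s}{(s-1)(1-y)}=\frac{B_q}{\Delta(1-y)}.$$
Consequently,
$$\Delta\beta\le\frac{1-\delta}{1-\delta/2}\,B_q\le\Big(1-\frac\delta2\Big)B_q,$$
so (1.1.1) holds with $\delta/2$ in place of $\delta$.

Let $q_0$ and $\kappa$ be the constants of Theorem 1.1 for $\delta/2$. Increase $K$ so that $K\ge q_0$ and $B_q/K\le\kappa$ for all $3\le q<q_0$. Then either $q\ge q_0$, or else $\Delta\ge K$ and $\beta\le B_q/\Delta\le\kappa$. In both cases Theorem 1.1 applies, and Sections 4.1–4.3 provide the algorithm. $\square$
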